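\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\La{\Lambda}
\def\la{\lambda}
\def\ep{\varepsilon}
\def\de{\delta}

\begin{document}
\title{On the sizes of the pieces of a $2D$ uniform spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the uniform spanning tree of a square grid with $N$ vertices. Cannon, Pegden and Tucker-Foltz proved that it can be cut into $k$ pieces of exactly equal size with probability at least some negative power of $N$. We determine the power: for every fixed $k$ the probability is of order $N^{-3(k-1)/8}$, and the fraction of $k$-component spanning forests with equal components is of order $N^{-2(k-1)}$. The same holds for arbitrary prescribed macroscopic sizes. We also prove that in the uniform spanning tree of $\Z^2$ the origin has exactly $s$ descendants with probability of order $s^{-11/8}$, as predicted by Manna, Dhar and Majumdar. The proofs partition the grid into cells which contribute independently to the sizes, and steer the sum of the contributions, an idea of van den Berg and Conijn from critical percolation.
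\end{abstract}

\section{Introduction and main results}
Let $G$ be the $n\times n$ grid, $N=n^2$ its number of vertices and $\tau$ its number of spanning trees. Let $T$ be a uniformly chosen spanning tree, with law $\P$. (See \cite{LP} for background.) A \emph{$k$-forest} is a spanning forest with $k$ components. We say that $T$ \emph{splits into} $N_1,\dots,N_k$ if the removal of some $k-1$ edges leaves components with exactly these numbers of vertices.

Cutting a random spanning tree is a standard way to generate partitions of a region into districts of equal size \cite{DDS}. The cost of the method depends on how often such a cut exists. Charikar, Liu, Liu and Vuong \cite{CLLV} conjectured that an inverse-polynomial fraction of the $k$-forests of a grid have equal components. Cannon, Pegden and Tucker-Foltz \cite{CPT} proved this, together with an inverse-polynomial lower bound on the probability that $T$ splits equally. They also showed that a split with a small relative error exists with probability bounded away from $0$. These results leave open the true order of the two quantities for exact sizes. As far as we know it has not been determined, even for $k=2$.

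There is an older question of the same kind in infinite volume. The uniform spanning tree of $\Z^2$, whose law we denote by $\P_\infty$, has one end. So the set $\mathcal D(x)$ of descendants of $x$ (the vertices, $x$ included, whose path to infinity contains $x$) is finite. Manna, Dhar and Majumdar \cite{MDM} predicted that $\P_\infty(|\mathcal D(0)|=s)$ decays like $s^{-11/8}$. The corresponding exponent $3/8$ for the \emph{tail} follows from the growth exponent of loop-erased random walk (\cite{K}, \cite{L}, \cite{BM}; see also \cite{BHJ}). Tail estimates, however, do not determine the probability of a single value $s$.

We answer both questions. The notation $\asymp$ means that the ratio of the two sides lies between positive constants.

\begin{theorem}\label{thm:grid}
Let $k\ge2$ and $\ep>0$. For all large $n$ and all integers $N_1,\dots,N_k\ge\ep N$ with sum $N$, the following hold, with constants depending only on $k$ and $\ep$.
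\begin{enumerate}[(i)]
\item $\P(T\text{ splits into }N_1,\dots,N_k)\asymp N^{-3(k-1)/8}$.
\item The fraction of the $k$-forests of $G$ with component sizes $N_1,\dots,N_k$ is $\asymp N^{-2(k-1)}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:past}
For all large integers $s$, $\ \P_\infty(|\mathcal D(0)|=s)\asymp s^{-11/8}$.
\end{theorem}

\noindent\textbf{Remark:} By \eqref{eq:main} below, the mean number of grid edges between the two halves of a uniform $2$-forest with equal components is $\asymp N^{5/8}$.

\smallskip
The main idea comes from the work of van den Berg and Conijn \cite{BC12} on the largest critical percolation cluster (see also \cite{BC13}). They fix a skeleton, given which the blocks of a partition contribute independently to the cluster size, and then steer the contributions one at a time so that their sum lands in a given interval. Their intervals have macroscopic length, whereas we need a single integer. We therefore use independent blocks on all scales, and combine steering with a bound on characteristic functions. Camia, Garban and Newman \cite{CGN} used blocks of frequency-dependent size in this way for the Ising magnetization.

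Section \ref{sec:ingr} collects the tools. Theorem \ref{thm:grid} is proved in Section \ref{sec:proof}, which starts with a sketch, and Theorem \ref{thm:past} in Section \ref{sec:past}.

\section{Ingredients for the proofs}\label{sec:ingr}
Distances and diameters are in the maximum norm, and $\La_r(z)=z+[-r,r]^2$, $\La_r=\La_r(0)$. The position of an edge is its midpoint. We omit harmless rounding. The positive constants $c,C$ may depend on $k$ and $\ep$ and may change from line to line.

Edges of the tree or forest under consideration are called open. A dual edge is open if it crosses a closed edge, and $T^*$ is the set of open dual edges. Paths are self-avoiding. Under $\P_\infty$, $T^*$ is distributed as a translate of $T$. Under $\P$ it is generated by Wilson's algorithm, with walks on the dual lattice stopped when they leave the grid.

A \emph{branch} is a finite set of vertices which is connected by open edges and joined to its complement by exactly one open edge, its \emph{stem}. An edge $e$ (primal or dual) is an \emph{$r$-trunk edge} if it lies on an open path which, on each side of $e$, reaches distance $r$ from $e$. We write $B(x,R)$ for the ball in the graph metric of $T$. We use the following results from the literature.

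\begin{theorem}\label{thm:lit}
\begin{enumerate}[(i)]
\item There is $\alpha>0$ such that, for all $r,\la\ge1$,
\[
\P_\infty\big(B(0,r^{5/4})\not\subset\La_{\la r}\big)+\P_\infty\big(|B(0,r^{5/4})|<r^2/\la\big)\le Ce^{-c\la^\alpha}.
\]
\item For all $\zeta,\eta>0$ there is $t>0$ such that, for all large $r$, the $\P_\infty$-probability that $\La_r$ contains a primal and a dual $\zeta r$-trunk edge within distance $tr$ of each other is at most $\eta$.
\end{enumerate}
\end{theorem}
Part (i) is due to Barlow and Masson \cite[Theorems 1.2 and 3.1]{BM}, combined with Lawler's result \cite{L} that the growth function of loop-erased walk is $\asymp r^{5/4}$. Part (ii) is Schramm's theorem that trunk and dual trunk do not touch \cite[Section 10]{S}. We need a version of (i) which holds throughout a box.

\begin{lemma}\label{lem:reg}
For all $r,\la\ge1$, with $\P_\infty$-probability at least $1-Ce^{-c\la^\alpha}$, both $T$ and $T^*$ have the following properties inside $\La_r$.
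\begin{enumerate}
\item[(R1)] Every path of diameter at least $r/\la$ has at least $\la^{-3}r^{5/4}$ edges.
\item[(R2)] There are at most $\la^4r^{5/4}$ edges which are $(r/\la)$-trunk edges.
\item[(R3)] Every path has at most $\la^4r^{5/4}$ edges.
\item[(R4)] Every branch of diameter at least $r/\la$ has at least $\la^{-6}r^2$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
By self-duality it suffices to treat $T$, and we may assume that $\la$ is large. Put $\rho=r/\la^2$. The claims are trivial if $\rho<1$, so let $\rho\ge1$ and $R=\lfloor\rho^{5/4}\rfloor$. We first show that, with the stated probability,
\begin{equation}\label{eq:balls}
|B(x,R)|\ge r^2/\la^5\quad\text{and}\quad B(x,R)\subset\La_{r/(20\la)}(x)\qquad\text{for all }x\in\La_{2r}.
\end{equation}
Let $\rho_j=4^{-j}\rho$, $\la_j=2^j\la/40$ and $W_j(x)=B(x,\rho_j^{5/4})\cap\La_{\la_j\rho_j}(x)$. Note that $y\in W_{j+1}(x)$ implies $W_{j+1}(y)\subset W_j(x)$. Call $x$ \emph{$j$-thin} if $|W_j(x)|<\rho_j^2/\la_j$. This is impossible for large $j$.

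If $x\in\La_{2r}$ is $0$-thin, take the last $j$ for which it is $j$-thin. Then at least $\rho_{j+1}^2/\la_{j+1}$ vertices $y\in\La_{3r}$ satisfy $|W_{j+1}(y)|<32\rho_{j+1}^2/\la_{j+1}$. If $x$ is not $0$-thin but violates the inclusion in \eqref{eq:balls}, then at least $\rho^2/\la_0$ vertices $y$, those of $W_0(x)$, satisfy $B(y,2R)\not\subset\La_{\la_0\rho}(y)$. By Theorem \ref{thm:lit}(i) and Markov's inequality, \eqref{eq:balls} fails with probability at most
\[
C\sum_{j\ge0}r^2\la_j\rho_j^{-2}e^{-c\la_j^\alpha}\le Ce^{-c\la^\alpha}.
\]

Assume \eqref{eq:balls}. A path with at most $5R$ edges starting in $\La_r$ stays within distance $r/(4\la)$ of its start, which gives (R1). Call $x\in\La_r$ \emph{deep} if it has a descendant $x'$ which is $2R$ generations below it. The ball $B(x',R)$ lies in $\La_{2r}$ and consists of descendants of $x$ between $R$ and $3R$ generations below $x$. For distinct deep vertices whose generations agree modulo $3R$ these balls are disjoint. Hence there are at most $3R\cdot25\la^5\le75\la^{5/2}r^{5/4}$ deep vertices. The lower endpoint of an $(r/\la)$-trunk edge is deep. So are all but $4R$ vertices of any path, and so is the top vertex of a branch of diameter at least $r/\la$. This gives (R2)--(R4).
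\end{proof}

For a partition $\xi$ of the boundary vertices of $\La_{4r}$, let $\P^\xi$ be the law of the uniform spanning tree of $\La_{4r}$ with the vertices in each class identified. Comparisons between boundary conditions are familiar (see for instance \cite{BLR}). We prove the form we need.

\begin{lemma}\label{lem:comp}
For all $r\ge1$, all $\xi,\xi'$ and all events $E$ determined by the edges in $\La_r$, we have $\P^\xi(E)\le C\,\P^{\xi'}(E)$.
\end{lemma}
\begin{proof}
Let $\omega$ be a spanning forest of $\La_r$ whose components all meet $\partial\La_r$. (Other configurations have probability $0$.) Let $H_0=\La_{4r}$, and obtain $H_1$ by contracting the open and deleting the closed edges of $\omega$. For a function $g$ on $\partial\La_{4r}$, let $h_i$ be its harmonic extension to $H_i$ and $D_i(g)$ the Dirichlet energy of $h_i$. Let $V_\xi$ be the space of functions $g$ which are constant on the classes of $\xi$ and vanish on one fixed class. The matrix-tree theorem and the Schur complement formula give
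\[
\P^\xi(\omega)/\P^{\rm wired}(\omega)=\det(D_1|_{V_\xi})/\det(D_0|_{V_\xi}).
\]
Let $q_i(g)$ be the energy of $h_i$ in the annulus $\La_{3r}\setminus\La_{2r-1}$. With a linear cut-off across this annulus, replace $h_i$ on $\La_{2r}$ by its average over the annulus. The result is an extension of $g$ to both graphs, so Poincar\'e's inequality gives $D_{1-i}\le D_i+Cq_i$.

The increments of $h_i$ are harmonic within distance of order $r$ of the annulus. By the mean value inequality, each of the $O(r^2)$ squared increments in $q_i$ is at most $Cr^{-2}D_i(g)$. Each of them is a quadratic form of rank one in $g$. So the trace of $q_i$ relative to $D_i$ on $V_\xi$ is bounded, and $\det(D_{1-i}|_{V_\xi})\le e^C\det(D_i|_{V_\xi})$ for $i=0,1$.
\end{proof}

By the spatial Markov property, for such an event $E$ the probabilities $\P_\infty(E)$ and $\P(E)$ (if $\La_{4r}\subset G$) are comparable, also after conditioning on edges outside $\La_{4r}$.

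The last ingredient is a two-sided variant of the steering lemma in \cite{BC12}.

\begin{lemma}\label{lem:steer}
Let $0<a\le a'$. Let $Z_1,\dots,Z_m$ be independent, and suppose that each of the events $Z_i\in[a,a']$ and $-Z_i\in[a,a']$ has probability at least $\eta$. If $|y|\le ma$, then $|\sum_iZ_i-y|\le a'$ with probability at least $\eta^m$.
\end{lemma}
\begin{proof}
Require the first event if $Z_1+\dots+Z_{i-1}\le y$, and the second otherwise. The distances $d_i$ from the partial sums to $y$ then satisfy $d_i\le\max(d_{i-1}-a,a')$.
\end{proof}

\section{Proof of Theorem \ref{thm:grid}}\label{sec:proof}
\subsection{Cells, and a sketch of the argument}
We number the components of a $k$-forest $F$, call them \emph{colours}, and write $X=(X_1,\dots,X_k)$ for their sizes. A \emph{completion} of $F$ is a set $f$ of $k-1$ edges such that $F\cup f$ is a spanning tree. Let $\Phi_0$ be the number of $F$ with $X=(N_1,\dots,N_k)$, and $\Phi_1$ the number of pairs $(F,f)$ consisting of such a forest and a completion. We will prove
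\begin{equation}\label{eq:main}
\Phi_0\asymp\tau N^{-(k-1)},\qquad\Phi_1\asymp\tau\,n^{5(k-1)/4}N^{-(k-1)}.
\end{equation}
Throughout, $b=\ep/(100k)$.

An \emph{$r$-cell} is a square $Q=z+\{0,\dots,r-1\}^2$ with $z\in r\Z^2$. A \emph{configuration} in $Q$ is a spanning forest of $Q$ whose components all meet the set $\partial Q$ of boundary vertices. Its \emph{pattern} is the partition it induces on $\partial Q$. If we replace the configuration by another one with the same pattern, we create no cycle and change no connection between vertices outside the interior of $Q$. The patterns, together with the edges outside the cells, are our skeleton.

\begin{definition}
Let $\de>0$ and consider a configuration in an $r$-cell $Q$. A branch is \emph{big} if it lies in the interior of $Q$ and has at least $\de r^2$ vertices. An edge is \emph{flexible} if each endpoint belongs to at least $\de r^{5/4}$ big branches. The cell is \emph{tame} if all its open paths, primal or dual, have at most $r^{5/4}/\de$ edges. It is \emph{useful} for a set $\gamma$ of dual edges if it is tame and $\gamma$ crosses at least $\de r^{5/4}$ of its flexible edges.
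\end{definition}

The argument runs as follows. Every long dual path, and in particular the interface between two colours, has many useful cells. In such a cell a big branch can be passed from one colour to the other without changing the skeleton, and different cells can do this independently. Cells of side $|\theta|^{-1/2}$ then make the characteristic function of $X$ small at frequency $\theta$, which gives the upper bounds. For the lower bounds we first construct pieces of almost the right sizes. Cells along one part of each interface spread the size over an interval of length of order $N$. We do not control the position of this interval, so we steer cells along another part of the interface to move it onto the target.

\subsection{Useful cells along dual paths}
A \emph{crossing} of $(L,y)$ is an open dual path from $\La_L(y)$, stopped when it first leaves $\La_{2L}(y)$.

\begin{lemma}\label{lem:useful}
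There are $\de,c_1>0$ and an integer $r_*$ with the following property. Let $\mathcal B(r,L,y)$ be the event that some crossing of $(L,y)$ has fewer than $c_1L/r$ useful $r$-cells. Then, for $L\ge r\ge r_*$,
\[
\P_\infty(\mathcal B(r,L,y))\le Ce^{-L/r}.
\]
The same bound holds under $\P$ if $\La_{16L}(y)\subset G$.
\end{lemma}
\begin{proof}
Call $z\in r\Z^2$ \emph{good} if every crossing of $(r,z)$ has a useful $r$-cell. This depends only on the edges in $\La_{4r}(z)$. Given $\eta>0$, we claim that $0$ is good with probability at least $1-4\eta$ if $\de$ is small and $r$ is large. We discard four events, each of probability at most $\eta$.

First, the middle part of a crossing has diameter at least $r/6$ and consists of $(r/4)$-trunk edges. By (R1) we may assume that it always has at least $ar^{5/4}$ edges, where $a=a(\eta)>0$.

Second, by (R2) and translation invariance, a given dual edge is an $(r/4)$-trunk edge with probability at most $Cr^{-3/4}$. So the expected number of such edges in $\La_{2r}$ within distance $3\zeta r$ of a cell boundary is at most $C\zeta r^{5/4}$. For a small fixed $\zeta$ we may assume that their number is less than $ar^{5/4}/2$.

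Third, by Theorem \ref{thm:lit}(ii) we may assume, for some $t\in(0,\zeta)$, that no primal $\zeta r$-trunk edge is within distance $tr$ of a dual one in $\La_{4r}$. Fourth, we assume (R1)--(R4) in $\La_{4r}$ for a fixed $\la\ge20/t$.

Now every crossing crosses at least $ar^{5/4}/2$ edges $e$ which are dual to $(r/4)$-trunk edges and lie at distance at least $3\zeta r$ from all cell boundaries. Start at either endpoint of such an $e$ and follow the path to infinity while it is within distance $tr$ of $e$. None of the edges traversed is a $\zeta r$-trunk edge. Hence each is the stem of a branch which contains that endpoint and lies within distance $2\zeta r$ of $e$, so in the interior of the cell. By (R1), at least $\la^{-3}r^{5/4}$ of these stems come after the path has reached distance $tr/2$. By (R4), their branches have at least $\la^{-6}r^2$ vertices. So for small $\de$ all these $e$ are flexible. They lie in at most $25$ cells, which are tame by (R3). This proves the claim.

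We may assume $L\ge100r$. The points $z\in r\Z^2$ for which $\La_r(z)$ meets a given crossing of $(L,y)$ contain a path in $r\Z^2$ (diagonal steps allowed) with $m=\lfloor L/(2r)\rfloor$ points, starting in $\La_{L+r}(y)$. Each good point on it yields a useful cell, and each cell arises a bounded number of times. Any $m/2$ points include $cm$ points whose boxes $\La_{16r}(z)$ are disjoint. By Lemma \ref{lem:comp}, the probability that some such path has $m/2$ points which are not good is at most $C(L/r)^28^m2^m(C\eta)^{cm}$. For small $\eta$ this is at most $Ce^{-L/r}$.

The event $\mathcal B(r,L,y)$ depends only on $\La_{4L}(y)$, so Lemma \ref{lem:comp} gives the last statement.
\end{proof}

From now on $\de$ and $r_*$ are fixed.

\subsection{Independent contributions of the cells}
To \emph{regraft} a big branch $S$ is to replace its stem by another edge between $S$ and its complement. This preserves the pattern and can be undone by regrafting $S$ again.

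Call a configuration \emph{fair} if all its open primal and dual paths have at most $l=3r^{5/4}/\de$ edges. A regrafting opens one primal and one dual edge, so it turns a tame configuration into a fair one. A fair configuration admits at most $l^2/\de$ regraftings. Indeed, there are at most $1/\de$ minimal big branches, since they are disjoint. The stems of the big branches containing a given one lie on one open path. Finally, the edges leaving a branch, other than its stem, are crossed by one open dual path.

We now define a random operation, \emph{shaking} an $r$-cell. If $r>r_*$, each regrafting from a fair configuration to a fair configuration is carried out with probability $\de^3/(20r^{5/2})$. With the remaining probability, which is at least $1/2$, nothing happens. If $r=r_*$, the configuration is resampled uniformly among those with the same pattern. In both cases the transition matrix is symmetric.

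We identify colours by root vertices and shake, independently, disjoint cells which contain no root. When a completion $f$ is fixed, the cells also avoid its endpoints. Shaking then preserves counting measure on the forests with these roots (and this completion). It does not change the colours on the cell boundaries. Hence, given the initial forest, \emph{the change of $X$ is a sum of independent contributions $\Delta_Q$, one for each cell}.

For a set $I$ of colours, call a cell \emph{$I$-active} if it is useful for the set of dual edges separating colours in $I$ from colours not in $I$.

Let $0\ne\theta\in[-\pi,\pi]^{k-1}\times\{0\}$, with maximum norm $|\theta|$. Link colours $i,j$ if $\theta_i$ and $\theta_j$ are at distance less than $|\theta|/k$ modulo $2\pi$. The component $I(\theta)$ of colour $k$ does not contain all colours. We say that $r\ge r_*$ \emph{matches} $\theta$ if $r^2|\theta|\ge1/64$, and either $r^2|\theta|\le1$ or $r=r_*$.

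\begin{lemma}\label{lem:shake}
Let $Q$ be an $I$-active $r$-cell.
\begin{enumerate}[(i)]
\item If $r>r_*$, then with probability at least $\de^5/20$ shaking moves between $\de r^2$ and $r^2$ vertices from one colour in $I$ to one colour not in $I$. The same holds in the opposite direction.
\item If $I=I(\theta)$ and $r$ matches $\theta$, then $|\E e^{\mathrm i\theta\cdot\Delta_Q}|\le e^{-c}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a flexible edge between $I$ and its complement, choose a big branch containing its endpoint on the required side, and regraft this branch along the edge. This gives at least $\de^2r^{5/2}$ different moves, which proves (i).

For $r>r_*$, the moves in (i) have $|\theta\cdot\Delta_Q|\in[\de/(64k),2]$, while $\Delta_Q=0$ with probability at least $1/2$. This gives (ii).

For $r=r_*$ the number of configurations is bounded. So it suffices to find a configuration with the given pattern in which an interior leaf has a neighbour on the other side, the two \emph{sides} being $I$ and its complement. Among all configurations with this pattern, and all interior branches adjacent to the other side, take a branch $S$ of minimal size. One exists because $Q$ is active. Let $u\in S$ be adjacent to the other side, and suppose that $S\ne\{u\}$.

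Every lattice component of $S\setminus\{u\}$ has a neighbour outside $S$. If each has such a neighbour on the side of $S$, attach them all to that side and attach $u$ to the other. Then $\{u\}$ contradicts minimality. Otherwise some component $S'$ has all its neighbours outside $S$ on the other side. It does not touch the stem of $S$, so we can choose the tree on $S$ such that $S'$ hangs from $u$ by one edge. Then $S'$ contradicts minimality. Hence $S=\{u\}$.
\end{proof}

\subsection{The upper bounds}\label{sec:upper}
Let $v=(v_1,v_1',\dots,v_k,v_k')$ be roots at distance at least $bn$ from each other and from $\partial G$. Let $\mathcal F$ be the set of $k$-forests in which $v_i$ and $v_i'$ have colour $i$ for all $i$. A forest counted by $\Phi_0$ belongs to $\mathcal F$ for at least $(\ep N/2)^{2k}$ of the at most $N^{2k}$ choices of $v$. So it suffices to prove the upper bounds in \eqref{eq:main} for forests in $\mathcal F$, uniformly in $v$.

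Put $L=\lfloor bn/(1000k)\rfloor$. Let $\mathcal Z$ be the set, of bounded size, of all $z\in L\Z^2$ with $\La_{20L}(z)\subset G$.

\begin{lemma}\label{lem:interface}
Let $F\in\mathcal F$, let $f$ be a completion and let $I$ be a non-empty proper set of colours. There is $z\in\mathcal Z$ such that $\La_{20L}(z)$ avoids $v$ and $f$, and some crossing of $(L,z)$ consists of dual edges separating $I$ from its complement.
\end{lemma}
\begin{proof}
The vertices at distance at least $bn/3$ from the roots and from $\partial G$ form a connected set, which meets every colour. So it contains an edge $e$ between $I$ and its complement. The dual edges separating $I$ from its complement form a graph with even degrees, so one of its cycles crosses $e$. This cycle visits the exterior face or surrounds a root. Hence it has points at all distances up to $bn/6$ from $e$. The edges of $f$ rule out a set of distances of total length at most $50kL\le bn/20$. Choose $z$ near a remaining point.
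\end{proof}

Let $w(F)$ be the number of completions of $F$. We use the two weights $W_0=1/w(F)$ and $W_1=n^{-5(k-1)/4}$. The sums below run over pairs $(F,f)$ with $F\in\mathcal F$.

\begin{lemma}\label{lem:mass}
For $a\in\{0,1\}$ and every set $E$ of spanning trees, $\sum W_a\mathbf 1\{F\cup f\in E\}\le C\tau\,\P(E)^{1/2}$.
\end{lemma}
\begin{proof}
Let $Y$ be the number of $(bn/2)$-trunk edges of $T$, and $Z$ the least length of a crossing of $(L,z)$ with $z\in\mathcal Z$. Every edge of $f$ is counted by $Y(F\cup f)$. By Lemma \ref{lem:interface}, at least $Z(F\cup f)$ grid edges join any $I$ to its complement. Attaching the colours one at a time, we get $w(F)\ge Z(F\cup f)^{k-1}/(k-1)!$. By the Cauchy--Schwarz inequality it is therefore enough to bound, uniformly in $n$, each moment of $n^{5/4}/Z$ and of $Y/n^{5/4}$.

For the first variable use (R1) and Lemma \ref{lem:comp}. For the second, let $d\ge C$ be dyadic, and cover the edges at distance between $d$ and $2d$ from $\partial G$ by $Cn/d$ boxes of radius $bd/2$. By (R2) and Lemma \ref{lem:comp}, the contribution of one box to $Y$ has $L^p$ norm at most $C_pd^{5/4}$. Hence $\|Y\|_p\le Cn+C_p\sum_{d\le n}nd^{1/4}\le C_pn^{5/4}$, the sum being over dyadic $d$.
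\end{proof}

Given $\theta\ne0$, put $r=\max(r_*,\lfloor|\theta|^{-1/2}\rfloor)$, which matches $\theta$. Let $J(F,f)$ be the number of $I(\theta)$-active $r$-cells in $G$ avoiding $v$ and $f$. For $a=1$ we fix $f$ and shake all $r$-cells avoiding $v$ and $f$. For $a=0$ we first sum over $f$, which leaves counting measure on $\mathcal F$, and shake all $r$-cells avoiding $v$. In both cases invariance, independence and Lemma \ref{lem:shake}(ii) give
\[
\Big|\sum W_ae^{\mathrm i\theta\cdot X}\Big|\le\sum W_ae^{-cJ(F,f)}.
\]
Suppose $r\le L$. By Lemma \ref{lem:interface}, $J\ge c_1L/r$ unless $F\cup f\in\bigcup_{z\in\mathcal Z}\mathcal B(r,L,z)$. Lemmas \ref{lem:useful} and \ref{lem:mass} now yield
\begin{equation}\label{eq:fourier}
\Big|\sum W_ae^{\mathrm i\theta\cdot X}\Big|\le C\tau e^{-cn/r}\le C\tau\exp\big(-c\sqrt{N|\theta|}\big).
\end{equation}
For $r>L$ this bound follows from Lemma \ref{lem:mass} alone. The integral of the right-hand side over $[-\pi,\pi]^{k-1}$ is at most $C\tau N^{-(k-1)}$. Fourier inversion gives both upper bounds in \eqref{eq:main}.

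\subsection{Islands of almost the right size}
Take axis-parallel rectangles $R_1,\dots,R_{k-1}$ of areas $N_1,\dots,N_{k-1}$, at distance at least $10bn$ from $\partial G$, whose horizontal projections are at least $10bn$ apart. Rectangles of height $(1-\ep/4)n$ can be placed in this way. Let $u_i,p_i,q_i$ be the midpoints of the bottom, top and right sides of $R_i$.

Let $M$ be a large power of $4$ and put $\ell=bn/M^3$. An \emph{$i$-island} is a branch $S$ such that
\begin{enumerate}[(a)]
\item $\big||S|-N_i\big|\le C_1\ell^2$;
\item $S$ agrees with $R_i$ outside the union of $\La_{2bn}(u_i)$ and the $(bn/10)$-neighbourhood of $\partial R_i$.
\end{enumerate}
Let $\mathcal I$ be the event that, for each $i<k$, $T$ has a path in $\La_{3\ell}(u_i)$ of diameter at least $\ell/2$, every edge of which is the stem of an $i$-island.

\begin{lemma}\label{lem:island}
There are $C_1$ and $\kappa$ such that $\P(\mathcal I)\ge M^{-\kappa}$ for all large $M$ and all $n\ge n_0(M)$.
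\end{lemma}
\begin{proof}
As in \cite{CPT}, we guide the walks in Wilson's algorithm for $T^*$ and correct the area on decreasing scales. We describe the construction for one $i$, with $u_i$ as origin.

A walk \emph{follows} a polygonal curve $g$ if the two can be parametrized so that their distance is always at most $\sigma|g(t)|$. Here $\sigma$ is a small constant which does not depend on $M$. The curve below consists of $O(\log M)$ arcs, each with boundedly many corners and with length comparable to its distance from $0$. At the ends of these arcs we halve the tolerance. By the invariance principle and the strong Markov property, each arc is followed with conditional probability at least $c(\sigma)$.

Let $\ell_j=4^{-j}bn$ for $0\le j\le m$, where $\ell_m=\ell$. The curve starts at $(\ell,0)$ and runs counterclockwise along $\partial R_i$ to $(-\ell_0,0)$. In stage $j<m$ it joins by segments the points
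\[
(-\ell_j,0),\quad(-3\ell_j/4,h_j),\quad(-\ell_j/2,0),\quad(-\ell_{j+1},0),
\]
where $|h_j|\le\ell_j/4$ is chosen at the start of the stage. From $(-\ell,0)$ it goes straight down and out of the grid.

At the start of stage $j$ (or of the descent, if $j=m$), close the current loop-erasure by a dual path within distance $2\sigma\ell_j$ of the segment $[-\ell_j,\ell]\times\{0\}$. Call the resulting closed curve $\Gamma_j$. Let $a_j$ be $8\ell_j^2$ plus the number of vertices outside $\La_{2\ell_j}$ around which $\Gamma_j$ winds an odd number of times. A loop erased at time $t$ has diameter $O(\sigma|g(t)|)$. So loop-erasure only affects winding numbers in a tube of relative width $O(\sigma)$ around $g$, and the part of $\Gamma_j$ outside $\La_{2\ell_j}$ is never erased later. It follows that
\[
|a_0-N_i|\le C\sigma n^2,\qquad|a_{j+1}-a_j+h_j\ell_j/4|\le C\sigma\ell_j^2.
\]
Take $h_j=4(a_j-N_i)/\ell_j$. For small $\sigma$, induction gives $|a_j-N_i|\le\ell_j^2/16$, so this choice is allowed. The tubes for different $i$ are disjoint. Thus, with probability at least $M^{-C}$, all $k-1$ walks follow their curves. Let $\gamma_i\subset T^*$ be their loop-erasures.

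We claim that there is $K$, independent of $M$, such that with conditional probability at least $1-1/(2k)$ every dual vertex in $\La_{3\ell}$ is joined to $\gamma_i$ by a path of $T^*$ in $\La_{K\ell}$. This is the finiteness argument of \cite{S}. Continue Wilson's algorithm, for $j=0,1,\dots$, from a $2^{-j}\beta\ell$-net of $\La_{(3+2^{-j/2})\ell}$, until the net contains all dual vertices of that box. By Beurling's estimate, some walk from net $0$ leaves $\La_{K\ell}$ before it stops with probability at most $C\beta^{-2}K^{-1/2}$. Until it has moved distance $2^{-j/2}\ell/4$, a walk from net $j+1$ is within $2^{-j}\beta\ell$ of the tree already built, which is connected to the exterior. So some such walk moves that far with probability at most $C\beta^{-2}4^j\exp(-c2^{j/2}/\beta)$. Choosing $\beta$ small and then $K$ large proves the claim.

Assume this event for all $i$, and let $M$ be so large that $2K\ell<\ell_0$. The path of $T$ from the centre of $R_i$ to a corner of $G$ crosses $\Gamma_m$, and it can only do so in $\La_{2\ell}$. Hence it has a subpath of diameter at least $\ell/2$ in $\La_{3\ell-1}$. For an edge $e$ of this subpath, consider the dual cycle separating the two components of $T\setminus e$. Modulo $2$, it is the sum of the dual edge of $e$, two paths in $\La_{K\ell}$, and an arc of $\gamma_i$ with both ends in $\La_{K\ell}$. Such an arc either lies in $\La_{2K\ell}$ or coincides with $\Gamma_m$ outside that box. The first case is impossible, because the cycle separates the centre from the corner. So the set enclosed by the cycle satisfies (b), and (a) with $C_1=CK^2$.
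\end{proof}

\subsection{End of the proof of Theorem \ref{thm:grid}}\label{sec:lower}
Until we fix $M$, constants do not depend on it. Put
\[
r=\ell/M,\qquad r_j=\max(r_*,\lfloor4^{-j}r\rfloor),\qquad L_j=2^{-j}\ell\qquad(0\le j\le j_*),
\]
where $j_*$ is the first index with $r_j=r_*$. Put also $r'=\lfloor c_2\ell/M^2\rfloor$, with $c_2$ determined in \eqref{eq:plateau} below.

We exclude, for each $i<k$, the event $\mathcal B(r',bn/4,q_i)$ and all events $\mathcal B(r_j,L_j,z)$ with $z\in L_j\Z^2\cap\La_{bn}(p_i)$. By Lemma \ref{lem:useful} their total probability is at most
\[
Ce^{-cM^5}+C\sum_j4^jM^6e^{-c2^jM},
\]
which is less than $M^{-\kappa}/4$ for large $M$. We also require (R1)--(R4) in each $\La_{4\ell}(u_i)$, with $\la=\la(M)$ so large that this fails with probability less than $M^{-\kappa}/4$. By Lemma \ref{lem:island}, at least $\tau M^{-\kappa}/2$ trees in $\mathcal I$ remain.

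From such a tree remove, for each $i<k$, one edge of the path in the definition of $\mathcal I$. Give the $i$-island colour $i$, with its root at the centre of $R_i$. Give the rest colour $k$, with its root at a corner of $G$. The boundary of the $i$-island meets $\La_\ell(y_i)$ for some $y_i\in\ell\Z^2\cap\La_{bn/2}(p_i)$. By (R1) and the pigeonhole principle, we obtain a set $\mathcal A$ of pairs $(F,f)$, all with the same $y_1,\dots,y_{k-1}$, such that
\begin{equation}\label{eq:A}
|\mathcal A|\ge c(M)\,\tau\,n^{5(k-1)/4}.
\end{equation}
An open dual edge of the island's boundary in $\La_{3\ell}(u_i)$ is either an $\ell$-trunk edge, or lies on one of the two open dual paths in $\La_{4\ell}(u_i)$ that follow this boundary from the removed edge. By (R2) and (R3) there are at most $C(M)n^{5/4}$ such edges. Hence the pairs in $\mathcal A$ involve at least $c(M)\tau$ different forests.

We shake two families of cells for each $i$. They do not depend on $(F,f)\in\mathcal A$, avoid $f$ and the roots, and contain only the colours $i$ and $k$. Fix $(F,f)\in\mathcal A$, and write $\mathbf P$ and $\mathbf E$ for the randomness of shaking.

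\smallskip
\emph{Spreading.} The annuli $A_j=\La_{\ell+20L_j}(y_i)\setminus\La_{\ell+10L_j}(y_i)$ are disjoint. Shake all $r_j$-cells in $A_j$, for all $j\le j_*$, and let $\Delta$ be the resulting change of $X_i$. Clearly $|\Delta|\le C\ell^2$.

The boundary of the island crosses $A_j$. So it contains a crossing of some $(L_j,z)$ with $z\in L_j\Z^2$ and $\La_{4L_j}(z)\subset A_j$, and at least $c_1L_j/r_j\ge c2^j$ of the cells in $A_j$ are $\{i\}$-active. For $r^{-2}\le|t|\le\pi$, take the first $j$ with $r_j^2|t|\le1$, or $j=j_*$ if there is none. Then $r_j$ matches the vector with $i$-th coordinate $t$ and other coordinates $0$, and $16^j\ge cr^2|t|$. By Lemma \ref{lem:shake}(ii),
\[
|\mathbf Ee^{\mathrm it\Delta}|\le\exp\big(-c(r^2|t|)^{1/4}\big).
\]
Fourier inversion gives $|\mathbf P(\Delta=x+1)-\mathbf P(\Delta=x)|\le Cr^{-4}$ for all $x$. A most likely value $x_0$ of $\Delta$ has $|x_0|\le C\ell^2$ and probability at least $c\ell^{-2}$. As $r^4/\ell^2=\ell^2/M^4$, there is $c_2>0$ such that
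\begin{equation}\label{eq:plateau}
\mathbf P(\Delta=x)\ge c\ell^{-2}\qquad\text{for all integers $x$ with }|x-x_0|\le(c_2\ell/M^2)^2.
\end{equation}

\emph{Steering.} Shake all $r'$-cells in $\La_{bn}(q_i)$, and let $\Delta'$ be the resulting change of $X_i$. The boundary of the island contains a crossing of $(bn/4,q_i)$, so the number $m$ of $\{i\}$-active cells is at least $cn/r'$. Put $y=N_i-X_i(F)-x_0$. Then
\[
|y|\le C\ell^2,\qquad m\,\de r'^2\ge cnr'\ge cM\ell^2.
\]
We now fix $M$ so large that all earlier requirements hold and $|y|\le m\de r'^2$. By Lemma \ref{lem:shake}(i), Lemma \ref{lem:steer} applies to the active cells, with $a=\de r'^2$ and $a'=r'^2$. Each other cell stays unchanged with probability at least $1/2$, and the total number of cells is bounded in terms of $M$. Therefore
\[
\mathbf P(|\Delta'-y|\le r'^2)\ge c(M).
\]
On this event the integer $N_i-X_i(F)-\Delta'$ lies in the interval in \eqref{eq:plateau}. Since $\Delta$ and $\Delta'$ are independent, the new size of colour $i$ is exactly $N_i$ with probability at least $c/N$.

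\smallskip
These events are independent for different $i$. So every element of $\mathcal A$ is turned into one with $X=(N_1,\dots,N_k)$ with probability at least $cN^{-(k-1)}$. Shaking preserves counting measure, both on forests and on pairs with given $f$. Together with \eqref{eq:A} and the count of forests following it, this gives both lower bounds in \eqref{eq:main}.

It remains to deduce the theorem. An edge used to split $T$ into $N_1,\dots,N_k$ cuts $T$ into two parts, the smaller of which has one of at most $2^k$ sizes $s\in[\ep N,N/2]$. Parts of the same size $s\le N/2$ cut off by different edges are disjoint, so there are at most $1/\ep$ edges for each $s$. Hence a tree splits in a bounded number of ways, and the probability in (i) is $\asymp\Phi_1/\tau\asymp N^{-3(k-1)/8}$.

For (ii) we need that the number of $k$-forests is $\asymp\tau N^{k-1}$. The upper bound holds because every forest has a completion. For the lower bound, Lemma \ref{lem:comp} shows that each vertex away from $\partial G$ is a leaf with probability at least $c$. So at least $c\tau$ trees have at least $cN$ leaves. Detach $k-1$ leaves from such a tree; each resulting forest arises from at most $4^{k-1}$ trees. This completes the proof of Theorem \ref{thm:grid}. \qed

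\section{Proof of Theorem \ref{thm:past}}\label{sec:past}
Let $\mu(s)$ be the expected number of branches of size $s$ containing $0$. By translation invariance,
\[
\mu(s)=\sum_x\P_\infty\big(0\in\mathcal D(x),\ |\mathcal D(x)|=s\big)=s\,\P_\infty(|\mathcal D(0)|=s).
\]
So we must show that $\mu(s)\asymp s^{-3/8}$. Removing an edge $f$ from the path from $0$ to infinity leaves two colours, with roots $0$ and $\infty$. Let $X_1$ be the size of the finite one. Shaking finitely many cells preserves $\P_\infty$, since it is a local operation which preserves the uniform spanning tree measure of every large box.

For the upper bound, note that for large $s$ at least half of the vertices of any set of size $s$ are at distance at least $\sqrt s/4$ from a given vertex. Hence the terms with $|x|\ge\sqrt s/4$ contribute at least $\mu(s)/2$. For dyadic $n\ge\sqrt s/16$, consider the edges $f$ at distance between $n$ and $2n$ from $0$. If $f$ is on the path from $0$ to infinity, it is an $n$-trunk edge. By (R2), the number of such $f$ has $L^2$ norm at most $Cn^{5/4}$. The dual cycle between the two colours crosses $f$ and surrounds $0$. So, with $L=n/100$, it contains a crossing of some $(L,z)$, where $z\in L\Z^2\cap\La_{3n}$ and $\La_{20L}(z)$ avoids $0$ and $f$.

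These two facts replace Lemmas \ref{lem:mass} and \ref{lem:interface}. Shaking the cells in $\La_{4n}$ which avoid $0$ and $f$, we get as in \eqref{eq:fourier}
\[
\Big|\sum_f\E_\infty\big[e^{\mathrm itX_1};\ f\text{ is on the path from $0$ to }\infty\big]\Big|\le Cn^{5/4}e^{-cn\sqrt{|t|}},\qquad|t|\le\pi.
\]
By Fourier inversion these edges contribute at most $Cn^{-3/4}$ to $\mu(s)$. Summing over dyadic $n$ gives $\mu(s)\le Cs^{-3/8}$.

For the lower bound take $k=2$, $\ep=1/200$, $n=\lceil10\sqrt s\rceil$ and $N_1=s$. Centre $G$ at $0$, and let $R_1$ be the square of area $s$ centred at $0$. The event $\mathcal I$ is then determined by the edges in $\La_{n/10}$, so $\P_\infty(\mathcal I)\ge cM^{-\kappa}$ by Lemmas \ref{lem:comp} and \ref{lem:island}. The estimates for the excluded events in Section \ref{sec:lower} hold under $\P_\infty$, and the spreading and steering steps concern a fixed configuration. That argument therefore applies with $\P_\infty$ in place of normalized counting measure. It gives $\mu(s)\ge cn^{5/4}/N\ge cs^{-3/8}$. \qed

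\end{document}
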